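\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Cl}{\mathrm{Cl}_D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Joint Linnik problems at the optimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

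\begin{abstract}
We prove that the simultaneous equidistribution conjecture of Michel and Venkatesh holds almost everywhere down to the smallest scale allowed by the class number, for any number of factors and uniformly in the quaternion algebras and their levels. For example, the reductions of the CM elliptic curves of fundamental discriminant $-D$ at distinct non-split primes $p_1,\dots,p_k$ equidistribute jointly, in total variation, once $p_1\cdots p_k\le D^{1/2-\eps}$. We also find the sharp exponents for almost all shrinking balls in the mixing conjecture and in the conjecture of Aka, Einsiedler and Shapira. The small split primes needed in the proof come from the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

The $h=D^{1/2+o(1)}$ ideal classes of an imaginary quadratic field of discriminant $-D$ can be seen in many places: as points on the modular surface, as integer points on a sphere, or as supersingular elliptic curves modulo a non-split prime. By the work of Linnik \cite{Li} and Duke \cite{Du}, each of these images becomes equidistributed. Michel and Venkatesh \cite{MV} conjectured that different images are also asymptotically independent.

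For two fixed spaces this is now largely understood. Blomer, Brumley and Radziwi\l\l\ \cite{BBR} treated two distinct quaternion algebras, and the variant of Aka--Einsiedler--Shapira \cite{AES}, assuming a small zero-free region for $L(s,\chi_{-D})$. That assumption follows from the zero-free half-plane of \cite{OA}. Kim \cite{Ki} has used the same half-plane to prove the mixing conjecture, in which the two algebras coincide.

We ask how far this independence persists when the spaces grow or the resolution is refined. A set of $h$ points cannot fill a space that has been divided into many more than $h$ cells. We show that for distinct algebras there is no other restriction. Here is an informal version of our main result, Theorem \ref{main}.

\begin{theorem}\label{informal}
A diagonal class group orbit of CM points on a product of $k$ quaternionic varieties, attached to pairwise non-isomorphic algebras over $\Q$, gives the expected mass to almost every ball of measure at least $h^{-1+\eps}$. This holds for all large fundamental discriminants, and the algebras and levels may vary with $D$. The same is true for the Gau{\ss} orthogonal complement construction, and for self-products with a generic shift.
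\end{theorem}

For a single sphere, equidistribution at this scale was proved by Ellenberg, Michel and Venkatesh \cite{EMV} under a splitting condition. Variance estimates under the Lindel\"of hypothesis, and unconditional results for thin annuli, are in \cite{BRS, HR}. The argument of \cite{EMV} rests on Linnik's basic lemma, a sharp upper bound for the number of pairs of nearby points. On a product, the analogous bound is a difficult Diophantine problem; see \cite{KWY, Ki} for related counts. The earlier joint results all concern fixed spaces and fixed test functions, whether they come from measure rigidity \cite{EL, AES, Kh, ALMW}, from $L$-functions and periods \cite{BB, BBK, BBR}, or from high moments \cite{Ki}.

Our proof does not bound the number of all close pairs. It shows instead that the CM points in a typical cell are Zariski dense in a quantitative sense. This statement does not depend on the size of the cell, as long as the cell contains $D^\eps$ points, and that is why we reach the optimal scale. The resulting error term, $\exp(-c\log D/\log\log D)$, also improves on the logarithmic rates of \cite{BB, BBR} at a fixed scale.

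The preprint \cite{OA} is used only once, to count split primes in Lemma \ref{primes}. Without it, our theorems hold for every $D$ that satisfies the conclusion of that lemma. We use neither Duke's theorem nor any subconvexity bound.

\section{Examples and the main theorem}

Throughout, $-D<-4$ is a fundamental discriminant, $E=\Q(\sqrt{-D})$ has ring of integers $\OO_E$ and class group $\Cl$ of order $h$, and
\[
L=\exp(\log D/\log\log D).
\]
In this section the constant $c>0$ and the implied constants depend only on $\eps$ and on the number $k$ of factors.

\subsection{Simultaneous supersingular reduction}

Let $\mathcal S_p$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\mathbb F}_p$. It has $p/12+O(1)$ elements. Let $p_1,\dots,p_k$ be distinct primes which do not split in $E$, and choose a place of $\overline\Q$ above each. Reduction defines a map $\mathrm{red}$ from the $h$ curves with CM by $\OO_E$ to $\mathcal S_{p_1}\times\dots\times\mathcal S_{p_k}$. Aka, Luethi, Michel and Wieser \cite{ALMW} proved its equidistribution for fixed $p_i$, when two fixed auxiliary primes split in $E$.

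\begin{theorem}\label{ss}
\begin{enumerate}
\item If $p_1\cdots p_k\le D^{1/2-\eps}$, then
\[
\sum_{e\in\mathcal S_{p_1}\times\dots\times\mathcal S_{p_k}}\bigg|\frac{|\mathrm{red}^{-1}(e)|}{h}-\prod_{i=1}^k\frac{24}{(p_i-1)|\mathrm{Aut}(e_i)|}\bigg|\ll L^{-c}.
\]
\item For primes of any size, the image of $\mathrm{red}$ has $\min(h,p_1\cdots p_k)D^{o(1)}$ elements.
\end{enumerate}
\end{theorem}

Thus almost every $k$-tuple of supersingular curves has a common CM lift of discriminant $-D$ when $D>(p_1\cdots p_k)^{2+\eps}$. Almost none has such a lift when $D<(p_1\cdots p_k)^{2-\eps}$.

\subsection{Orthogonal lattices}

Let $d\not\equiv7\bmod 8$ be squarefree and let $E=\Q(\sqrt{-d})$. For $x\in\Z^3$ with $|x|^2=d$, the shape of the oriented lattice $x^\perp\cap\Z^3$ is a point $\tau_x$ of $Y_0(1)=\mathrm{SL}_2(\Z)\backslash\mathbb H$. Given $0<r_1,r_2\le1$ and $(u,z)\in S^2\times\mathbb H$, let $\mathcal N(u,z)$ count the pairs $(x,\tau)$, with $\tau\in\mathbb H$ above $\tau_x$, such that $x/\sqrt d$ is within $r_1$ of $u$ and $\tau$ is within $r_2$ of $z$. Its mean is $\overline{\mathcal N}\asymp hr_1^2r_2^2$. All integrals below are taken against the invariant probability measure.

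\begin{theorem}\label{orth}
If $r_1r_2\ge d^{-1/4+\eps}$, then
\[
\int_{S^2\times Y_0(1)}\big|\mathcal N/\overline{\mathcal N}-1\big|\ll L^{-c}.
\]
\end{theorem}

For equal radii the threshold is $d^{-1/8}$. If $r_1r_2\le d^{-1/4-\eps}$ then $\overline{\mathcal N}\to0$, so the exponent cannot be improved.

\subsection{Mixing}

Let $z_a\in Y_0(1)$ be the Heegner point of $a\in\Cl$. For $s\in\Cl$ let $N(s)$ be the least norm of an integral ideal in $s$. Define $\mathcal N_s$ as above, for the points $(z_a,z_{sa})$ and two discs of radius $r\le 1$.

\begin{theorem}\label{mix}
If $r\ge D^\eps\max(D^{-1/8},N(s)^{-1/2})$, then
\[
\int_{Y_0(1)\times Y_0(1)}\big|\mathcal N_s/\overline{\mathcal N_s}-1\big|\ll L^{-c}.
\]
\end{theorem}

Both terms in the maximum are necessary. For the second, note that the points lie on the Hecke correspondence of level $N(s)$, whose $r$-neighbourhood has measure $O(N(s)^{1+o(1)}r^2)$.

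\subsection{The general setting}\label{setting}

For $1\le i\le k$ we are given the following data:
\begin{itemize}
\item a quaternion algebra $B_i$ over $\Q$ of discriminant $\Delta_i$, possibly split;
\item an Eichler order $\OO_i$ of reduced discriminant $q_i$, and a maximal order $\MM_i\supset\OO_i$;
\item an embedding $\iota_i:E\to B_i$ with $\iota_i(\OO_E)\subset\OO_i$;
\item a radius $0<r_i\le1$.
\end{itemize}
We also fix speeds $\nu_1=\dots=\nu_{k-1}=1$ and $\nu_k=\nu\in\{1,2\}$, with $k\ge2$ if $\nu=2$.

Put $\G_i=B_i^\times/\mathbb G_m$ and $\G=\prod\G_i$, and let $K_i$ be the image of $\widehat\OO_i^\times$ in $\G_i(\A_f)$. The set $\mathcal H_i=\{z\in B_i\otimes\R:z^2=-D\}$ is a sphere or a two-sheeted hyperboloid, on which $\G_i(\R)$ acts by conjugation. Let $d_i$ be its invariant metric of curvature $\pm1$. Define
\[
Y_i=\G_i(\Q)\backslash\big(\mathcal H_i\times\G_i(\A_f)/K_i\big),\qquad Y=Y_1\times\dots\times Y_k,
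\]
and let $\mu$ be the probability measure on $Y$ induced by Haar measure. We use the distance
\[
\dist=\max_i\,d_i/r_i,
\]
which is infinite between different connected components. Apart from cusps, $Y$ consists of about
\[
V=\prod_{i=1}^kq_ir_i^{-2}
\]
balls of radius one. The \emph{joint packet} consists of the points
\[
x_a=\big[\iota_i(\sqrt{-D}),\,\iota_i(\hat a)^{\nu_i}\big]_{1\le i\le k}\in Y\qquad(a\in\Cl),
\]
where $\hat a$ is a finite id\`ele representing $a$. Other base points are obtained by changing $\iota_i$ and by changing $\OO_i$ within its genus.

Call a pair $i\ne j$ \emph{parallel} if $B_i\simeq B_j$ and $\nu_i=\nu_j$. For such a pair, let $\mathcal L_{ij}$ be the set of levels of the Eichler orders $\sigma(\MM_i)\cap\MM_j$, where $\sigma:B_i\to B_j$ runs over the isomorphisms with $\sigma\iota_i=\iota_j$. Put $N_{ij}=\min\mathcal L_{ij}$ and
\[
M=\min\Big(D^{1/2},\ \min_{(i,j)\text{ parallel}}\frac{N_{ij}\Delta_j}{\min(r_i,r_j)^2}\Big).
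\]
If there are no parallel pairs, then $M=D^{1/2}$.

\begin{theorem}\label{main}
For every $k\ge1$ and $\eps>0$ there is $c>0$ with the following property. If $V\le D^{-\eps}M$, then every function $F:Y\to[-1,1]$ which is $1$-Lipschitz for $\dist$ satisfies
\[
\frac1h\sum_{a\in\Cl}F(x_a)=\int_YF\,d\mu+O_{k,\eps}(L^{-c}).
\]
\end{theorem}

Let us deduce the examples. For Theorem \ref{ss}(1), let $\OO_i$ be the endomorphism ring of the reduction at $p_i$ of a fixed CM curve, let $\iota_i$ be reduction of endomorphisms, and take $r_i=\nu=1$. By Deuring's correspondence, the components of $Y_i$ are indexed by $\mathcal S_{p_i}$ and have the stated masses, and $\mathrm{red}$ records the component of $x_a$ (see \cite{ALMW}). Now take $F$ constant on each component, with suitable values $\pm1$.

For the other two theorems, let $F(y)$ be the average of $\mathrm{sgn}(\mathcal N-\overline{\mathcal N})$ over the product of discs around a lift of $y$. Then $F$ is $O(1)$-Lipschitz, and unfolding gives
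\[
\int|\mathcal N/\overline{\mathcal N}-1|=\frac1h\sum_aF(x_a)-\int F\,d\mu.
\]
Modulo the Hurwitz units, the set in Theorem \ref{orth} is a union of one or two joint packets with $\Delta_1=2$, $\Delta_2=1$ and $\nu=2$ \cite[Section 2.2]{BBR}, and we apply this identity to each of them. In Theorem \ref{mix} we take $B_1=B_2=\mathrm{Mat}_2(\Q)$, $\iota_1=\iota_2$ and maximal orders $\OO_2=\mathfrak s\OO_1\mathfrak s^{-1}$ with $\mathfrak s\in s$. Then $V=r^{-4}$ and $N_{12}=N(s)$, as the proof of Lemma \ref{levels} shows. Theorem \ref{ss}(2) is proved in Section \ref{image}.

\begin{remark}
The same choice of orders can be made in the algebra ramified at $\infty$ and at an inert prime $p\le D^{-\eps}\min(D^{1/4},N(s))$. It shows that for almost all $(e,e')\in\mathcal S_p^2$, the quaternary lattice $\mathrm{Hom}(e,e')$ represents the binary quadratic form attached to $s$.
\end{remark}

\begin{remark}
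We do not obtain a power saving in $D$. At polynomially small scales our results therefore concern almost every ball, and not every ball. Shifts with $N(s)=D^{o(1)}$ are outside the range of Theorem \ref{main}; at a fixed scale they are covered by \cite{Ki}.
\end{remark}

\subsection{Strategy and outline}

We divide the packet into cells of radius one. The CM points of a cell are embeddings of $E$ into one and the same order of $\prod B_i$, and so define points of $\mathbb P^1(E)^k$.

\medskip
\emph{Step 1: Section \ref{sec:dense}.} We show that these points do not lie on a subvariety of degree $D^{o(1)}$. If they did, a family of such subvarieties of least dimension would be transported from cell to cell by small split primes. Relations in the class group then force each subvariety to be invariant under the tori attached to most of its CM points, and these tori generate $\G$. The use of B\'ezout's theorem with small split primes is reminiscent of the approach to the Andr\'e--Oort conjecture in \cite{EY}.

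\medskip
\emph{Step 2: Sections \ref{sec:sieve}--\ref{sec:spread}.} A split prime moves a CM point to a Hecke neighbour, which is determined by the reduction of the point in $\mathbb P^1(\mathbb F_p)^k$. By the inverse sieve principle of Helfgott--Venkatesh \cite{HV} and Walsh \cite{Wa}, Step 1 implies that these neighbours are well spread. The spectral gap then prevents the packet from concentrating on a small set.

\medskip
\emph{Step 3: Section \ref{sec:end}.} We average $F$ over many translations which preserve the packet. The average is small outside a small set, and Step 2, at a higher level, shows that the packet mostly avoids this set. This is the scheme of Linnik's method as presented in \cite{EMV}. Averages over products of many varying split primes also appear in \cite{Ki}. We need only a crude large deviation bound, because Step 2 loses so little.

\section{Reduction to statements about cells}\label{sec:reduction}

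From now on we consider sequences of data as in Section \ref{setting}, with $D\to\infty$, with $k$, $\nu$ and $0<\eps<1/2$ fixed, and with $V\le D^{3k}$. All terms $D^{o(1)}$ are uniform in the points and cells involved. A statement which holds for large $D$ along every such sequence holds uniformly for large $D$. We use Siegel's estimate $h=D^{1/2+o(1)}$ and the bound $|\Cl[2]|\le2^{\omega(D)}\le L$, valid for large $D$. Standard facts on quaternion orders can be found in \cite{Vo}.

\subsection{Primes, Hecke operators and volumes}

Let $\PP(x)$ be the set of primes in $(x,2x]$ which split in $E$ and do not divide $q_1\cdots q_k$. For each of them we fix one prime ideal $\p$ above $p$.

\begin{lemma}\label{primes}
For large $D$ and $x\ge(\log D)^{30}$ we have $|\PP(x)|\ge x/(3\log x)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{OA}, no Dirichlet $L$-function has a zero in $\Re s>7/8$. The explicit formula then gives $\sum_{p\le x}\chi_{-D}(p)\log p\ll x^{7/8}\log^2(Dx)$, which is $o(x)$ in our range. Only $O(\log D)$ primes divide $Dq_1\cdots q_k$.
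\end{proof}

For $p\nmid q_i$, the $p$-component of $\G_i(\A_f)/K_i$ is the vertex set of a $(p+1)$-regular tree. Let $T_{i,p^e}$ be the operator which averages over the vertices at distance $e$. Since $\nr(\widehat\OO_i^\times)=\widehat\Z^\times$, no automorphic character occurs in the space $L^2_0(Y_i)$ of functions of mean zero. The Jacquet--Langlands correspondence and the bound $p^{7/64}$ for Satake parameters \cite{KS} therefore give
\begin{equation}\label{gap}
\|T_{i,p^e}\|_{L^2_0(Y_i)}\le p^{-3/8}\qquad(e=1,2)
\end{equation}
for $p$ larger than an absolute constant. We write $T_p=\bigotimes_iT_{i,p}$.

For a finite set $\Sigma\subset Y$, let $\Sigma^\rho$ be its closed $\rho$-neighbourhood. For $y\in Y$, let $\mult(y)$ be the number of $\gamma\in\G(\Q)$ which move a given lift of $y$ by distance at most $4$.

\begin{lemma}\label{volumes}
\begin{enumerate}
\item For $0<\rho\le\rho'\le3$ we have $\mu(\Sigma^{\rho'})\ll(\rho'/\rho)^{2k}\mu(\Sigma^\rho)$.
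\item If $\Sigma_1$ lies in the image of $\Sigma$ under a Hecke correspondence of degree $n$, then $\mu(\Sigma_1^\rho)\le n\mu(\Sigma^\rho)$.
\item The ball of radius $1/2$ around $y$ has measure at least $D^{-o(1)}(V\mult(y))^{-1}$.
\item We have $\mult(x_a)\ll D^{k/2}$. The number of $a\in\Cl$ such that $\mult(y)>Z$ for some $y$ within distance $1$ of $x_a$ is $\ll LD^{1/2}(\log D)Z^{-1/k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $o\in\prod\mathcal H_i$ and put $\Omega_\rho=\{u\in\G(\R):\dist(uo,o)\le\rho\}$. The preimage of $\Sigma^\rho$ in $\G(\Q)\backslash\G(\A)$ is the preimage of $\Sigma$ multiplied on the right by $\Omega_\rho$. Now cover $\Omega_{\rho'}$ by $O((\rho'/\rho)^{2k})$ right translates of $\Omega_\rho$.

(2) If $T$ is the corresponding averaging operator, then $1_{\Sigma_1^\rho}\le nT1_{\Sigma^\rho}$.

(3) The area of $Y_i$ is $q_iD^{o(1)}$, and the projection to $Y$ of a lifted ball is at most $\mult(y)$-to-one.

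(4) The multiplicity is a product over $i$. The elements counted in the $i$-th factor are represented by units of an order. After a real conjugation, these units lie in a fixed compact subset of $B_i\otimes\R$. If $B_i$ is a division algebra, their differences have non-zero integral norm, so there are $O(1)$ of them. If $B_i$ is split, there are $O(\Im z)$, where $z$ is the image of $y_i$ in the standard fundamental domain of $Y_0(1)$. The image of $x_a$ is a Heegner point of height $\sqrt D/(2n)$, where $n$ is the least norm in its class, and each Heegner point occurs at most $|\Cl[2]|$ times. Finally, $\OO_E$ has $O(x\log D)$ ideals of norm at most $x\le D$.
\end{proof}

\subsection{Cells}

A lift of a point of the packet is a pair $(v,g)=(v_i,g_i)_i$ with $v_i\in B_i$ and $v_i^2=-D$. We regard $v_i$ also as the embedding $E\to B_i$ sending $\sqrt{-D}$ to $v_i$. It maps $\OO_E$ into the order $\OO_i(g_i)=B_i\cap g_i\widehat\OO_ig_i^{-1}$. We define $\MM_i(g_i)$ in the same way. Fractional ideals act on lifts by
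\[
\n\cdot(v,g)=\big(v_i,\,v_i(\hat\n)^{\nu_i}g_i\big)_i,
\]
where $\hat\n$ is an id\`ele generating $\n$. This action commutes with $\G(\Q)$ and covers $x_a\mapsto x_{\n a}$. A principal ideal $(\alpha)$ acts on $(v,g)$ as the element $(v_i(\alpha)^{\nu_i})_i\in\G(\Q)$.

The centralizer of $v_i$ is $v_i(E)$, and it meets $\MM_i(g_i)$ in $v_i(\OO_E)$. This has two consequences. Every lift has trivial stabilizer in $\G(\Q)$, since $\OO_E^\times=\{\pm1\}$. Moreover the $i$-th coordinate of $x_a$ determines $a^{\nu_i}$, even if $\OO_i$ is replaced by $\MM_i$.

Choose a maximal set of points of the packet with mutual distances greater than $1$, and call them centres. Partition $\Cl$ into \emph{cells} $C$, one for each centre $x_C$, so that $\dist(x_a,x_C)\le1$ for $a\in C$. We fix lifts
\[
\tilde x_C=(v_C,g_C),\qquad\tilde x_a=(v_a,g_C),\qquad\dist(v_a,v_C)\le1\quad(a\in C).
\]

Fix isomorphisms $B_i\otimes E\simeq\mathrm{Mat}_2(E)$ and an embedding $E\subset\C$. Let $\lambda(v)\in X=\mathbb P^1(\C)^k$ be the tuple of eigenlines of the $v_i$ for the eigenvalue $\sqrt{-D}$. The map $\lambda$ is $\G(\Q)$-equivariant. The degree of an algebraic subset of $X$ is the sum of the degrees of its irreducible components in the Segre embedding. It is invariant under $\G(\C)$, and it satisfies B\'ezout's inequality $\deg(W\cap W')\le\deg W\deg W'$ \cite[Example 12.3.1]{Fu}.

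For $A\subset\Cl$, let $\vol(A)$ be the measure of the $1$-neighbourhood of $\{x_a:a\in A\}$. We say that $A$ is \emph{$\eps$-confined} if
\[
V\vol(A)\le D^{-\eps}M.
\]
Under the hypothesis of Theorem \ref{main}, every set is $\eps$-confined.

\subsection{Three auxiliary theorems}

The first theorem is Step 1.

\begin{theorem}\label{dense}
Let $A\subset\Cl$ be $\eps$-confined, with $|A|=hD^{-o(1)}$. There is no family of proper algebraic subsets $W_C\subset X$ of degree $D^{o(1)}$ such that $\lambda(v_a)\in W_C$ for every cell $C$ and every $a\in A\cap C$.
\end{theorem}

A \emph{$p$-neighbour} of $g_C$ is obtained by moving one step in each of the $k$ trees at $p$. There are $(p+1)^k$ of them. For $p$ split, each $a\in C$ selects the neighbour
\[
u_p(a)=\big(v_{a,i}(\hat\p)g_{C,i}\big)_i.
\]

\begin{theorem}\label{sieve}
Fix $b\ge1$. Let $\delta=L^{-b}$, $\beta=\delta^{2k+2}$ and $\PP=\PP(P)$, where $\delta^{-3}\le P\le D^{o(1)}$. Let $A_0\subset\Cl$ be $\eps$-confined. For each cell $C$ and each $p\in\PP$, let $R_{C,p}$ be a set of at most $\beta(p+1)^k$ of the $p$-neighbours of $g_C$. Then, for large $D$,
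\[
\sum_C\big|\{(a,p)\in(A_0\cap C)\times\PP:\ u_p(a)\in R_{C,p}\}\big|\le\delta h|\PP|.
\]
\end{theorem}

The third theorem takes the place of Linnik's basic lemma on the product.

\begin{theorem}\label{spread}
For every $b\ge1$ there is $b'=b'(k,b)$ such that the following holds for large $D$. If $\nu=2$, assume that $V\le D^{1/2-\eps}$. Then every $\eps$-confined set $A\subset\Cl$ with $|A|\ge hL^{-b}$ satisfies $\vol(A)\ge L^{-b'}$.
\end{theorem}

Each of these theorems is used to prove the next, and the last one implies Theorem \ref{main}.

\section{Zariski density: proof of Theorem \ref{dense}}\label{sec:dense}

\subsection{Preparatory lemmas}\label{pairs}

Let $v,v'\in B_i$ satisfy $v^2=v'^2=-D$ and $v'\ne\pm v$. Write $v'=tv+u$, where $t\in\Q$ and $u\ne0$ anticommutes with $v$. The elements anticommuting with $v$ form a line over the field $\Q(v)$, and this line contains an invertible element. Hence $u$ is invertible. Since $u^2=-D(1-t^2)$, we have $t\ne\pm1$. Put
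\[
n=\nr(v-v')=2D(1-t),\qquad w=vv'-v'v=2vu,\qquad J=w^2=-n(4D-n).
\]
Then $nJ\ne0$, and $v,v',w$ is a basis of the space $B_i^0$ of elements of trace zero.

If $d_i(v,v')\le2$, then $t$ is the cosine or the hyperbolic cosine of this distance, so
\begin{equation}\label{nsize}
0<|n|\ll D\,d_i(v,v')^2,\qquad0<|J|\ll D^2.
\end{equation}
If $v$ and $v'$ lie in an order, then $n$ and $J$ are integers and the order contains $\Z[v,w]$. Therefore
\begin{equation}\label{discdiv}
\text{the reduced discriminant of an order containing $v$ and $v'$ divides $4DJ$.}
\end{equation}
The same holds locally at each prime.

The next lemma is the classical count underlying Linnik's basic lemma. We include a proof to exhibit the uniformity in $B_i$.

\begin{lemma}\label{linnik}
Suppose that $\nu_i=1$ and $0<|n|\ll D$. There are $D^{o(1)}$ pairs $(a,a')$ which lie in a common cell and satisfy $v_{a',i}\ne\pm v_{a,i}$ and $\nr(v_{a,i}-v_{a',i})=n$.
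\end{lemma}

\begin{proof}
By the Skolem--Noether theorem, all pairs $(v,v')$ with invariant $n$ are conjugate under $B_i^\times$. Fix one. Then $(a,a')$ is determined by a coset $g\in\G_i(\A_f)/\widehat\MM_i^\times$ such that $\MM_i(g)$ contains $v(\OO_E)$ and $v'$. We count the local choices.

If $p\mid\Delta_i$, there are two choices, and $p\mid4DJ$. If $p\nmid\Delta_i$, the maximal orders containing $v(\OO_E)$ form a vertex, an edge or a line of the tree. By \eqref{discdiv}, those which also contain $v'$ have mutual distance at most $\mathrm{ord}_p(4DJ)$. So there are at most $\mathrm{ord}_p(4DJ)+1$ choices at every prime, and the divisor bound concludes the proof.
\end{proof}

\begin{lemma}\label{levels}
For a parallel pair we have $\sum_{m\in\mathcal L_{ij},\,m\ll D}1/m\le D^{o(1)}/N_{ij}$.
\end{lemma}

\begin{proof}
Identify $(B_i,\iota_i)$ with $(B_j,\iota_j)$. The isomorphisms $\sigma$ are then the conjugations by $\alpha\in E^\times$. Locally, $E_p^\times$ acts transitively on the maximal orders containing $\OO_E$, so $\MM_j=\mathfrak s\MM_i\mathfrak s^{-1}$ for a fractional ideal $\mathfrak s$. Scale $\alpha^{-1}\mathfrak s$ by a rational number to make it integral and primitive, and delete its prime factors above $\Delta_j$, which are ramified in $E$. The level of $\alpha\MM_i\alpha^{-1}\cap\MM_j$ is the norm of the resulting ideal.

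It follows that $N_{ij}\le\sqrt D$, and that $\mathcal L_{ij}$ consists of norms of primitive ideals from at most $|\Cl[2]|$ classes. Counting primitive lattice points in an ellipse shows that a class contains $O(1+x/\sqrt D)$ primitive ideals of norm at most $x$. Now sum over dyadic ranges beginning at $N_{ij}$.
\end{proof}

We also need a standard isoperimetric inequality.

\begin{lemma}\label{grid}
A subgraph with $n$ vertices of the grid $\Z^l$ has at most $n\log_2n$ edges, whatever the value of $l$.
\end{lemma}

\begin{proof}
A finite subgraph of minimum degree at least $t$ has at least $2^t$ vertices. Indeed, if $t\ge1$, some coordinate is not constant. The vertices where it is largest and those where it is smallest span disjoint subgraphs of minimum degree at least $t-1$, and we conclude by induction. We can therefore delete the vertices one at a time, removing at most $\log_2n$ edges with each.
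\end{proof}

\subsection{Transport between cells}

Suppose that Theorem \ref{dense} is false. Among all sequences of counterexamples, choose one for which $e=\max_C\dim W_C$ is constant and as small as possible.

By Lemma \ref{volumes}(4) there is $Z=D^{o(1)}$ such that, after discarding at most half of $A$, every cell meeting $A$ has $\mult(x_C)\le Z$. The balls of radius $1/2$ around the centres are disjoint. By parts (1) and (3) of the same lemma,
\begin{equation}\label{cells}
\text{$A$ meets at most $D^{o(1)}V\vol(A)\le D^{-\eps+o(1)}M$ cells.}
\end{equation}

Put $Q=(\log D)^{30}(h/|A|)^2=D^{o(1)}$ and $\mathcal Q=\PP(Q)$. By Lemma \ref{primes},
\begin{equation}\label{Qlarge}
h\log h=o(|A||\mathcal Q|).
\end{equation}
A \emph{transition} from $C$ is a pair $(C',\gamma)$, with $\gamma\in\G(\Q)$, such that
\begin{equation}\label{transition}
\p\p'^{-1}\cdot\tilde x_a=\gamma\tilde x_{a'}
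\end{equation}
for some $a\in A\cap C$, $a'\in A\cap C'$ and $p,p'\in\mathcal Q$. If $C$ meets $A$, then $(C,1)$ is a transition.

There are $D^{o(1)}$ transitions from each cell. To see this, note that $g'=\gamma g_{C'}$ differs from $g_C$ only at $p$ and $p'$, by at most two steps in each tree. So there are $Q^{O(1)}$ choices for $g'$. Given $g'$, the point $\gamma\tilde x_{C'}$ lies within distance $2$ of $(v_C,g')$. As the centres are separated, this leaves $O(1)$ choices for $C'$, and then at most $\mult(x_{C'})\le Z$ choices for $\gamma$.

Let $W'_C$ be the union of the following sets:
\begin{itemize}
\item the components of $W_C$ of dimension less than $e$;
\item the intersections $U\cap\gamma U'$, where $(C',\gamma)$ is a transition from $C$, where $U$ and $U'$ are $e$-dimensional components of $W_C$ and $W_{C'}$, and where $U\ne\gamma U'$.
\end{itemize}
Then $\dim W'_C<e$, and $\deg W'_C=D^{o(1)}$ by B\'ezout's inequality. For large $D$, fewer than half of the $a\in A$ have $\lambda(v_a)\in W'_C$, where $C$ is the cell of $a$. Otherwise these $a$ would, along a subsequence, give a counterexample with smaller $e$. Let $A_1$ be the set of the remaining elements of $A$.

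For $a\in A_1\cap C$, the point $\lambda(v_a)$ lies on a unique component $U_a$ of $W_C$, and $\dim U_a=e$. If $a,a'\in A_1$ satisfy \eqref{transition}, then $\lambda(v_a)=\gamma\lambda(v_{a'})$ lies in $U_a\cap\gamma U_{a'}$. By the definition of $W'_C$, this forces
\begin{equation}\label{transport}
U_a=\gamma U_{a'}.
\end{equation}

\subsection{Invariance under tori}

Let $\mathbf T_a\subset\G$ be the one-dimensional torus parametrized by $\alpha\mapsto(v_{a,i}(\alpha)^{\nu_i})_i$. Its Lie algebra is spanned by
\[
\xi_a=(\nu_iv_{a,i})_i\in\mathfrak g=B_1^0\oplus\dots\oplus B_k^0.
\]
Let $A_2$ be the set of $a\in A_1$ for which $U_a$ is not invariant under $\mathbf T_a$. We claim that $|A_2|=o(|A|)$.

Form the bipartite multigraph on $A_2\sqcup\Cl$ which has, for each $a\in A_2$ and $p\in\mathcal Q$, an edge from $a$ to $\p a$. A closed walk gives elements $a_0,a_1,\dots,a_l=a_0$ of $A_2$ and ideals $\n_s=\p_s\p_s'^{-1}$ such that $\n_s\cdot\tilde x_{a_{s-1}}=\gamma_s\tilde x_{a_s}$ for some $\gamma_s\in\G(\Q)$. The product $\n_1\cdots\n_l$ is a principal ideal $(\alpha)$. With $\gamma=\gamma_1\cdots\gamma_l$ we have
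\[
(\alpha)\cdot\tilde x_{a_0}=\gamma\tilde x_{a_0},\qquad U_{a_0}=\gamma U_{a_0},
\]
the second equation by \eqref{transport}. Stabilizers of lifts are trivial, so $\gamma=(v_{a_0,i}(\alpha)^{\nu_i})_i$.

The factorization of $(\alpha)$ involves only one prime ideal above each $p\in\mathcal Q$. If $(\alpha)\ne(1)$, then no non-zero power of $\alpha$ is rational, so $\gamma$ generates a Zariski dense subgroup of $\mathbf T_{a_0}$. This contradicts $a_0\in A_2$. Hence the product of the ideals along every closed walk is trivial.

Fix a base vertex in a connected component. To each vertex of that component assign the exponent vector in $\Z^{\mathcal Q}$ of the product of the ideals $\p^{\pm1}$ along a path from the base vertex. We have just shown that this vector is well defined. It determines the class of the vertex, and the parity of its coordinate sum determines the side of the graph. The component is thus a subgraph of the grid. Lemma \ref{grid} gives
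\[
|A_2||\mathcal Q|\le2h\log_2(2h),
\]
and the claim follows from \eqref{Qlarge}.

\subsection{End of the proof}

The set $A_1\setminus A_2$ has $hD^{-o(1)}$ elements. Divide it into \emph{clusters}, putting $a$ and $a'$ together when they lie in the same cell and $U_a=U_{a'}$. By \eqref{cells} and the degree bound, there are at most $D^{-\eps+o(1)}M\le D^{1/2-\eps+o(1)}$ clusters. We may therefore discard those with at most $2|\Cl[2]|$ elements.

Consider one of the remaining clusters, and let $\mathfrak h\subset\mathfrak g$ be the Lie algebra over $\Q$ generated by its vectors $\xi_a$. Then $\mathfrak h$ lies in the Lie algebra of the stabilizer of a non-empty proper subvariety of $X$. As $\G(\C)$ is connected and transitive on $X$, we have $\mathfrak h\ne\mathfrak g$.

On the other hand, within a cell $v_{a,i}$ determines $a^{\nu_i}$. So for each $i$ the cluster contains $a,a'$ with $v_{a',i}\ne\pm v_{a,i}$. By Section \ref{pairs}, $\mathfrak h$ projects onto each simple factor $B_i^0$. Let $\mathfrak k_i$ be the kernel of this projection. Suppose that the $\mathfrak k_i$ were distinct. Then each $\mathfrak k_j$ with $j\ne i$ would project onto $B_i^0$. Taking iterated brackets, so would $\bigcap_{j\ne i}\mathfrak k_j$, and we would have $\mathfrak h=\mathfrak g$.

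Hence $\mathfrak k_i=\mathfrak k_j$ for some $i\ne j$. This gives a Lie algebra isomorphism $\sigma:B_i^0\to B_j^0$ with $\sigma(\nu_iv_{a,i})=\nu_jv_{a,j}$ throughout the cluster. It preserves the Killing form, hence the reduced norm, and so it extends to an isomorphism of quaternion algebras. Comparing norms gives $\nu_i=\nu_j$, and this common value is $1$. Thus $(i,j)$ is parallel and
\begin{equation}\label{graph}
\sigma(v_{a,i})=v_{a,j}\qquad\text{for all $a$ in the cluster.}
\end{equation}
If there are no parallel pairs, we have reached a contradiction.

Otherwise we may restrict to clusters with the same pair $(i,j)$, keeping $hD^{-o(1)}$ elements. For such a cluster in a cell $C$, all the $v_{a,j}$ lie in the Eichler order
\[
\mathcal R=\sigma(\MM_i(g_{C,i}))\cap\MM_j(g_{C,j}).
\]
Its level $m$ belongs to $\mathcal L_{ij}$. Indeed, after conjugation by $\G(\Q)$ we may assume that one member $a$ of the cluster has the lift used to define $x_a$. Then $\sigma\iota_i=\iota_j$, and $\widehat{\mathcal R}$ is the conjugate of $\sigma(\widehat\MM_i)\cap\widehat\MM_j$ by $\iota_j(\hat a)$. By \eqref{nsize} and \eqref{discdiv} we also have $\Delta_jm\ll D^3$.

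There is a ring homomorphism
\[
\phi:\mathcal R\to\Z/m\Z\times\prod_{p\mid\Delta_j}\mathbb F_{p^2},
\]
given by the upper left matrix entry at the primes dividing $m$ and by the residue map at those dividing $\Delta_j$. The norm of every element of its kernel is divisible by $\Delta_jm$. Since $-D$ is fundamental, it has $O(2^{\omega(\Delta_jm)})=D^{o(1)}$ square roots in the target. Subdivide each cluster according to the value of $\phi(v_{a,j})$. There are still at most $D^{-\eps+o(1)}M$ parts. By the Cauchy--Schwarz inequality, the number of ordered pairs $(a,a')$ lying in a common part is at least
\begin{equation}\label{lower}
D^{1+\eps-o(1)}/M.
\end{equation}

At most $2h$ of these pairs have $v_{a',j}=\pm v_{a,j}$. For the others, \eqref{graph} gives
\[
n=\nr(v_{a,j}-v_{a',j})=\nr(v_{a,i}-v_{a',i}).
\]
By \eqref{nsize} we have $0<|n|\ll Dr^2$, where $r=\min(r_i,r_j)$. Moreover $\Delta_jm\mid n$ for some $m\in\mathcal L_{ij}$. By Lemmas \ref{linnik} and \ref{levels}, the total number of pairs is at most
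\[
2h+D^{o(1)}\sum_{m\in\mathcal L_{ij},\,m\ll D}\frac{Dr^2}{\Delta_jm}\le2h+\frac{D^{1+o(1)}r^2}{\Delta_jN_{ij}}\le\frac{D^{1+o(1)}}{M}.
\]
This contradicts \eqref{lower} and proves Theorem \ref{dense}. \qed

\section{An auxiliary polynomial: proof of Theorem \ref{sieve}}\label{sec:sieve}

Suppose that the conclusion fails along a subsequence. Let $A$ be the set of $a\in A_0$ such that $u_p(a)\in R_{C,p}$ for at least $\delta|\PP|/2$ primes $p\in\PP$, where $C$ is the cell of $a$. Then $A$ is $\eps$-confined and $|A|\ge\delta h/2$. We shall show that, for each cell $C$, the points $\lambda(v_a)$ with $a\in A\cap C$ lie on a hypersurface of degree $O(P)$. This contradicts Theorem \ref{dense}.

If for some $i$ we have $v_{a,i}=\pm v_{C,i}$ for all $a\in C$, then two fibres of the $i$-th projection form such a hypersurface. We assume that this is not the case.

\subsection{Coordinates in a cell}

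Fix $i$ and put $v_0=v_{C,i}$. Choose $v'\ne\pm v_0$ among the $v_{a,i}$ with $a\in C$, and form $w$ and $J=J_i$ from $v_0,v'$ as in Section \ref{pairs}. After a linear change of coordinates on the $i$-th factor of $X$, we may assume that the isomorphism $B_i\otimes E\simeq\mathrm{Mat}_2(E)$ is given by
\[
v_0\mapsto\begin{pmatrix}\sqrt{-D}&0\\0&-\sqrt{-D}\end{pmatrix},\qquad w\mapsto\begin{pmatrix}0&J\\1&0\end{pmatrix}.
\]
For $a\in C$ and $v=v_{a,i}$, expansion in the orthogonal basis $v_0,w,v_0w$ gives
\[
2DJ\,v=-J\tr(vv_0)\,v_0+D\tr(vw)\,w+\tr(vv_0w)\,v_0w.
\]
The three traces are integers, since all the elements lie in $\OO_i(g_{C,i})$. They are $O(D)$, $O(D^{3/2})$ and $O(D^2)$, since after a real conjugation each of $v_0,v',v$ has size $O(\sqrt D)$. A non-zero column of $2DJ(v+\sqrt{-D})$ is therefore a vector $\zeta_{a,i}\in\OO_E^2$ which spans the eigenline of $v$ and has entries of absolute value at most $D^5$. This bound does not depend on the level or the radius.

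Now let $p\in\PP$ with $p\nmid J$. The embedding $E\to E_{\bar\p}=\Q_p$ identifies $\OO_i(g_{C,i})\otimes\Z_p=\Z_p[v_0,w]$ with $\mathrm{Mat}_2(\Z_p)$. The vertex $g_{C,i}$ becomes the lattice $\Z_p^2$, and its neighbours correspond to the points of $\mathbb P^1(\mathbb F_p)$. As $\Z_p^2$ is a module over $v(\OO_E)\otimes\Z_p\simeq\Z_p\times\Z_p$, it is the direct sum of its intersections with the two eigenlines of $v$. The element $v(\hat\p)$ acts by a unit on the line through $\zeta_{a,i}$, and by $p$ times a unit on the other. So the neighbour $v(\hat\p)\Z_p^2$ corresponds to the reduction of the first line.

Thus for $p\nmid J_1\cdots J_k$ we may regard $R_{C,p}$ as a subset of $\mathbb P^1(\mathbb F_p)^k$, in such a way that
\[
u_p(a)=\lambda(v_a)\bmod\bar\p\qquad(a\in C).
\]
Call these primes good. Only $O(\log D)\le\delta|\PP|/4$ primes of $\PP$ are not good.

\subsection{The polynomial}

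Put $\ell=\lceil\delta^2P\rceil$ and define $H$ by $\log H=3^k\delta^2|\PP|\log(2P)$. Consider the polynomials in $k$ pairs of variables which are homogeneous of degree $\ell$ in each pair and have integer coefficients in $[0,H]$. Their number exceeds
\[
H^{(\ell+1)^k}\ge\exp\big(\beta(3P)^k|\PP|\log(2P)\big)\ge\prod_{p\in\PP}p^{|R_{C,p}|}.
\]
By the pigeonhole principle, some non-zero difference $\Phi$ of two of them vanishes modulo $p$ on $R_{C,p}$ for every good $p$.

Let $a\in A\cap C$. The algebraic integer $\Phi(\zeta_a)\in\OO_E$ is divisible by $\bar\p$ for at least $\delta|\PP|/4$ primes. If it is not zero, then taking norms and using Lemma \ref{primes} gives
\[
\delta P\ll\log|\Phi(\zeta_a)|\le\log H+k\log(\ell+1)+5k\ell\log D\ll\delta^2P\log D.
\]
This is impossible for large $D$, because $\delta\log D\to0$. So $\Phi$ vanishes at $\lambda(v_a)$ for every $a\in A\cap C$, as required. \qed

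\section{Non-concentration: proof of Theorem \ref{spread}}\label{sec:spread}

\subsection{An iteration}

Put
\[
\delta=L^{-b-1},\qquad\beta=\delta^{2k+2},\qquad P=\beta^{-4k-4}L^4,\qquad\PP=\PP(P).
\]
We prove the following claim for $b'$ large in terms of $k$ and $b$. The case $\nu=1$ is proved first, and the theorem for $k=1$ is then used in the case $\nu=2$.

\medskip
\emph{If $A$ is $\eps$-confined and $\vol(A)<L^{-b'}$, then there is $A'\subset\Cl$ with}
\begin{equation}\label{claim}
|A'|\ge|A|-(k+1)\delta h,\qquad\vol(A')\le\vol(A)/L.
\end{equation}

The claim implies the theorem. Indeed, $A'$ again satisfies its hypotheses, so we can apply it $\lfloor\log D\rfloor$ times. If $|A|\ge hL^{-b}$, the final set is non-empty and has volume at most $L^{-\lfloor\log D\rfloor}$. But every non-empty set has volume at least $D^{-O(1)}$, by parts (3) and (4) of Lemma \ref{volumes}.

\subsection{Proof of the claim}

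For $p\in\PP$ let
\[
\Sigma_p=\{[v_a,u_p(a)]:\ \p a\in A\}\subset Y.
\]
If $\nu=1$, this is the set of $x_a$ with $a\in A$. If $\nu=2$, each point of $\Sigma_p$ is obtained from such an $x_a$ by one step in the last tree. The function
\[
f_p=\max\big(0,\min(1,3-\dist(\cdot,\Sigma_p))\big)
\]
is $1$-Lipschitz. It equals $1$ on $\Sigma_p^2$ and vanishes outside $\Sigma_p^3$. By parts (1) and (2) of Lemma \ref{volumes},
\begin{equation}\label{fp}
\|f_p\|_2^2\le\int f_p\,d\mu\ll P^{\nu-1}\vol(A).
\end{equation}

Let $R_{C,p}$ be the set of $p$-neighbours $g'$ of $g_C$ with $[v_C,g']\in\Sigma_p^1$. For $a\in C$ we have
\[
T_pf_p(x_a)\ge|R_{C,p}|/(p+1)^k,
\]
and $u_p(a)\in R_{C,p}$ whenever $\p a\in A$. There are exactly $|A||\PP|$ pairs $(a,p)$ with $\p a\in A$. Their first coordinates lie in $A_0=\bigcup_p\p^{-1}A$. By Lemma \ref{volumes}(2) we have $\vol(A_0)\le P^{O(1)}\vol(A)$, so $A_0$ is $\eps/2$-confined.

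Apply Theorem \ref{sieve} to those $R_{C,p}$ which have at most $\beta(p+1)^k$ elements, replacing the others by the empty set. We find that at least $(|A|-\delta h)|\PP|$ pairs satisfy $T_pf_p(x_a)>\beta$. Hence there is a prime $p\in\PP$ such that $F=T_pf_p$ exceeds $\beta$ at $x_a$ for all $a$ in a set $A^*$ with $|A^*|\ge|A|-\delta h$.

Suppose that $\nu=1$. Put $A'=A^*$ and $F^\circ=F-\int F\,d\mu$. For large $b'$, \eqref{gap} and \eqref{fp} give
\begin{equation}\label{Fcirc}
F^\circ(x_a)\ge\beta/2\quad(a\in A'),\qquad\|F^\circ\|_2^2\ll P^{-1/2}\vol(A).
\end{equation}

Suppose that $\nu=2$. To recover the factor $P$ lost in \eqref{fp}, we use the spectral gap in two variables at once. Let $F_i$ be the function on $Y_i$ obtained by integrating $F$ over the other variables, and put
\[
F^\circ=F-\sum_iF_i+(k-1)\int F\,d\mu.
\]
This is the projection of $F$ onto the sum of the spaces $\bigotimes_{i\in I}L^2_0(Y_i)$ with $|I|\ge2$. Thus
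\[
\|F^\circ\|_2^2\le p^{-3/2}\|f_p\|_2^2\ll P^{-1/2}\vol(A).
\]
Consider the packet of speed one on the single factor $Y_i$, and let $S_i\subset\Cl$ index its points where $F_i\ge\beta/(2k)$. The function $F_i$ is non-negative and $1$-Lipschitz. Markov's inequality, \eqref{fp} and Lemma \ref{volumes}(1) show that the volume of $S_i$ in $Y_i$ is $O(\beta^{-3}PL^{-b'})$. For large $b'$ this is less than $L^{-b'(1,b+2)}$. Since $q_ir_i^{-2}\le V\le D^{1/2-\eps}$, the theorem for one factor gives $|S_i|<hL^{-b-2}$. As $|\Cl[2]|\le L$, at most $\delta h$ classes $a$ satisfy $a^{\nu_i}\in S_i$. Let $A'$ be obtained from $A^*$ by removing these classes for every $i$. Then \eqref{Fcirc} holds again.

In both cases $F^\circ$ is $(k+1)$-Lipschitz. It is therefore at least $\beta/4$ within distance $\beta/(4k+4)$ of the points $x_a$ with $a\in A'$. By Chebyshev's inequality and Lemma \ref{volumes}(1),
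\[
\vol(A')\ll\beta^{-2k-2}P^{-1/2}\vol(A)=L^{-2}\vol(A).
\]
This proves \eqref{claim}, and with it Theorem \ref{spread}. \qed

\subsection{Proof of Theorem \ref{ss}(2)}\label{image}

Let $I$ be the size of the image. The upper bound is trivial. In a definite algebra we have $|J|\le4D^2$ in Section \ref{pairs}. So if some $p_i$ exceeds $4D^2$, then \eqref{discdiv} shows that reduction at $p_i$ is at most two-to-one, and $I\ge h/2$.

Otherwise $V=p_1\cdots p_k\le D^{3k}$. Each component of $Y$ has measure $O(1/V)$, so $V\vol(\Cl)\ll I$. Theorem \ref{spread}, applied to $A=\Cl$, gives $I\gg\min(D^{1/2-\eps},VL^{-b'})$ for every fixed $\eps>0$. \qed

\section{Large deviations: proof of Theorem \ref{main}}\label{sec:end}

We may assume that $D$ is large. Replacing $F$ by $(F-\int F\,d\mu)/2$, we may also assume that $F$ has mean zero. Choose a positive integer $s$ so large that
\begin{equation}\label{schoice}
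\kappa=\frac{\eps}{62(k+1)s}\qquad\text{satisfies}\qquad\frac{(2^s-2k)\kappa}{30}>b'(k,1).
\end{equation}
Put $\Lambda=(\log D)^{30}$, $\ell=\lfloor\kappa\log L\rfloor$ and $\eta=2^{-\ell/20}$. Then $\eta\le L^{-\kappa/30}$.

\subsection{One averaging step}

Let $N$ be a product of $\ell$ distinct primes from $\PP(\Lambda)$, so that $N\le D^{31\kappa}$. For $n\mid N$ put $\n=\prod_{p\mid n}\p$ and $t_n=(\iota_i(\hat\n)^{\nu_i})_i$. The order
\[
\OO'_i=\OO_i\cap t_{N,i}\widehat\OO_it_{N,i}^{-1}
\]
is an Eichler order of reduced discriminant $q_iN^{\nu_i}$, and it contains $\iota_i(\OO_E)$. Keeping $\MM_i$, $\iota_i$ and $r_i$, we obtain a space $Y'$ with a joint packet $(x'_a)$. The parameter $M$ is unchanged, and $V$ is multiplied by at most $D^{31(k+1)\kappa}=D^{\eps/(2s)}$.

For $n\mid N$, the map $\pi_n:Y'\to Y$ given by $[z,g]\mapsto[z,gt_n]$ preserves measure, does not increase distances, and sends $x'_a$ to $x_{\n a}$. Put
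\[
F'=2^{-\ell}\sum_{n\mid N}F\circ\pi_n.
\]
This function is $1$-Lipschitz, is bounded by $1$ and has mean zero. Its average over the packet is the same as that of $F$.

\begin{lemma}\label{average}
We have $\|F'\|_2^2\le\eta^{10}$. Moreover, for $\theta\ge\eta$,
\[
\mu\{|F'|>2\theta\}\le2\eta^{-2}\big(\mu\{|F|>\theta\}^2+(\log D)^{-\ell}\big).
\]
\end{lemma}

\begin{proof}
For $n,n'\mid N$ put $m=nn'/(n,n')^2$. For $f\in L^2(Y)$, the inner product of $f\circ\pi_n$ and $f\circ\pi_{n'}$ equals $\langle Tf,f\rangle$, where $T=\prod_{p\mid m}\bigotimes_iT_{i,p^{\nu_i}}$. By \eqref{gap}, $T$ has norm at most $m^{-3/8}$ on functions of mean zero. Hence
\[
\|F'\|_2^2\le2^{-\ell}(1+\Lambda^{-3/8})^\ell\le2^{-\ell/2}=\eta^{10}.
\]

Let $S=\{|F|>\theta\}$. Call $n$ and $n'$ \emph{distant} if $m$ has more than $\ell/10$ prime factors. For a distant pair,
\[
\mu(\pi_n^{-1}S\cap\pi_{n'}^{-1}S)\le\mu(S)^2+\Lambda^{-3\ell/80}\le\mu(S)^2+(\log D)^{-\ell}.
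\]
Each $n$ is distant from all but $\sum_{j\le\ell/10}\binom\ell j\le2^{\ell/2}\le\eta2^{\ell-1}$ divisors of $N$. If $|F'(y)|>2\theta$, then $\pi_n(y)\in S$ for at least $\eta2^\ell$ values of $n$. So $y$ belongs to $\pi_n^{-1}S\cap\pi_{n'}^{-1}S$ for at least $\eta^24^\ell/2$ distant ordered pairs. Markov's inequality completes the proof.
\end{proof}

\subsection{End of the proof}

By Lemma \ref{primes} we can perform this step $s$ times, with disjoint sets of primes. We obtain functions $F^{(1)},\dots,F^{(s)}$, all with the same packet average as $F$. We claim that
\[
\mu\{|F^{(j)}|>2^{j-1}\eta\}\le\eta^{3+2^j}\qquad(1\le j\le s).
\]
For $j=1$ this follows from the first bound in Lemma \ref{average} and Chebyshev's inequality. The second bound gives the induction step, since $\eta\le1/4$ and $(\log D)^{-\ell}$ is smaller than any fixed power of $\eta$.

We now work on the last space, where $V\le D^{-\eps/2}M$, and write $x_a$ for the points of its packet. Let
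\[
A=\{a\in\Cl:|F^{(s)}(x_a)|>2^s\eta\}.
\]
Within distance $\eta$ of these points we have $|F^{(s)}|>2^{s-1}\eta$. By Lemma \ref{volumes}(1), $\vol(A)\ll\eta^{2^s-2k}$, and by \eqref{schoice} it follows that $\vol(A)<L^{-b'(k,1)}$. The set $A$ is $\eps/2$-confined, so Theorem \ref{spread} gives $|A|<h/L$. Therefore
\[
\Big|\frac1h\sum_{a\in\Cl}F^{(s)}(x_a)\Big|\le2^s\eta+\frac1L\ll L^{-\kappa/30}.
\]
This proves Theorem \ref{main} with $c=\kappa/30$. \qed

\end{document}
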